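\documentclass{elsarticle}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Pb}{\bar{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\bra}[1]{\langle #1 \rangle}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newdefinition{defn}[equation]{Definition}
\newdefinition{ex}[equation]{Example}
\newdefinition{rmk}[equation]{Remark}
\newproof{conventions}{Conventions}
\numberwithin{equation}{section}

\begin{document}

\begin{frontmatter}
\title{The Picard graded homotopy groups of $S_{K(2)}$ at $p \ge 5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the homotopy groups of the $K(2)$-local sphere at primes $p\ge5$ in every degree of the Picard group, including all determinant twists. The answer is given by generators and relations read off from a digit expansion of the degree. The groups of weight $k$ are annihilated by $p^2k(k-2)$, and this bound is sharp. The argument starts from the mod $p$ calculation and is independent of the integral calculation of Shimomura and Yabe.
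\end{abstract}
\end{frontmatter}

\section{Introduction}

The $K(n)$-local category has many more invertible objects than the ordinary spheres, and its homotopy groups are most naturally graded on its Picard group. For $n=2$ and $p\ge5$, a theorem of Hopkins (see \cite[Sec.~8]{Behrens}, \cite{Lader}) gives
$$ \mathrm{Pic}_{K(2)}\cong \ZZ_p\times\ZZ_p\times\ZZ/2(p^2-1), $$
with topological generators $S^1$ and the determinant sphere.

In integer degrees the homotopy of $S_{K(2)}$ is known. Miller, Ravenel, and Wilson computed $H^0M_0^2$ \cite{MRW}, Shimomura computed $H^*M_1^1$ \cite{Shimomura}, and Shimomura and Yabe obtained $H^*M_0^2$ from the $v_0$-Bockstein spectral sequence (BSS) \cite{SY}. Behrens \cite{Behrens} corrected and simplified their answer, using a technique of Goerss, Henn, Karamanov, and Mahowald which separates off the center of the Morava stabilizer group. He also interpolated it to $p$-adic spheres, but left the case of an arbitrary determinant twist open \cite[Sec.~8]{Behrens}.

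Modulo $p$ this problem does not arise, since there the determinant twist is a $p$-adic suspension \cite{Behrens}, \cite{GoerssHopkins}. The resulting groups need not be finitely generated \cite{HS}. The mod $p$ calculation has since been rederived by Lader \cite{Lader} and by Peterson and VanKoughnett \cite{PV}. In integer degrees, $\pi_*S_{K(n)}$ is now known rationally at all heights \cite{BSSW}, and finite generation is the subject of the recent preprint \cite{FG}. To our knowledge, the torsion in a general determinant twist has not been determined.

The difficulty can be located precisely. Let $\GG_2^1$ be the norm one subgroup of the extended Morava stabilizer group. Computing all twists is equivalent to computing $H^*(\GG_2^1;(E_2)_{2k})$ for $p$-adic $k$. This is the homotopy of the \emph{half sphere} $E_2^{h\GG_2^1}$, whose $K(1)$-localization is studied in \cite{Coheight}. The Shimomura-Yabe calculation sees this cohomology only modulo $pk$, and its Gross-Hopkins dual sees it only modulo $p(k-2)$. When $k\not\equiv0,2 \bmod p$, neither says more than the mod $p$ calculation.

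In this paper we compute these groups completely. To each degree $t$, with $k=(p-1)t$, we attach a module $R(t)$. It has one generator for each run of zeros in a digit expansion of $-t$, and four kinds of relations (Definition~\ref{defn:R}). Apart from the image of $J$, its dual, and two exceptional degrees, the cohomology in degree $t$ consists of the Pontryagin dual of $R(t)$ in $H^2$ and the completion of $R(t^*)$ in $H^3$, where $t^*$ is the dual degree (Theorem~\ref{thm:main}). This gives every Picard graded homotopy group of $S_{K(2)}$ (Theorem~\ref{thm:Pic}). In particular these groups are annihilated by $p^2k(k-2)$, and the bound is sharp (Corollary~\ref{cor:exp}). We determine only the additive structure, and do not treat the primes $2$ and $3$.

Our computational inputs are Shimomura's $v_1$-BSS and the elements $x_n$ of \cite{MRW}. We do not use the differentials of \cite{SY}. Instead we integrate two logarithmic cocycles over simplices, as in the classical construction of group cocycles from differential forms \cite{Dupont}, and obtain cochains whose coboundaries are known exactly. Truncated logarithms appear as mod $p$ cochains in \cite{PV}, and our indexing of classes is adapted from \cite[Sec.~9]{Behrens}.

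Section~\ref{sec:G1} sets up the $p$-adic degrees and recalls duality. Section~\ref{sec:M11} restates Shimomura's theorem in terms of digits. The logarithmic cochains are constructed in Section~\ref{sec:log}, and are used in Section~\ref{sec:BSS} to compute $v_0$-BSS differentials. Section~\ref{sec:L} assembles the cohomology of $\GG_2^1$. Section~\ref{sec:K2} deduces the homotopy groups and compares them with \cite{Behrens}.

\begin{conventions}
Throughout, $p\ge5$, $q=2(p-1)$, and $\nu$ is the $p$-adic valuation. We set $p^\infty=0$, write $x\doteq y$ if $x$ is a unit multiple of $y$, and write $N^\vee$ for the Pontryagin dual. From now on $H^*N$ means continuous cohomology of $\GG_2^1$. The coboundary is $d$, and the differentials of the $v_0$-BSS are $d_r$.
\end{conventions}

\section{The norm one subgroup}\label{sec:G1}

Write $E=E_2$ and $E_0=\WW[[u]]$, where $u=u_1$, and let $\mm=(p,u)$. In $E_*$ the element $v_2$ is a unit, $v_1$ is $u$ times a unit, and $v_i=0$ for $i\ge3$. For $g\in\GG_2$ we have $gv_1=v_1+pt_1(g)$.

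Let $\bra{\det}\colon\GG_2\to1+p\ZZ_p$ be the pro-$p$ part of the determinant and $\GG_2^1$ its kernel. Then
\begin{equation}\label{eq:split}
\GG_2=\GG_2^1\times(1+p\ZZ_p).
\end{equation}
The second factor is central. As in \cite{Behrens}, a central element $a$ acts on $\pi_{2i}E$ by $a^i$.

Let $T=\ZZ_p\times\ZZ/(p+1)$, which contains $\ZZ$ as a dense subgroup. Since $gv_2/v_2\in1+\mm$, the symbol $v_2^m$ makes sense for $m\in\ZZ_p$. For $t=m(p+1)-J\in T$ with $J\in\ZZ$ we put
$$ L_t:=E_{-qJ}\cdot v_2^m,\qquad k=k(t):=(p-1)t\in\ZZ_p. $$
Thus $L_t=E_{qt}$ for $t\in\ZZ$. If $p^r\mid D$, the finite module $L_t/(p^r,u^D)$ is a locally constant function of $t$. We also put
$$ P_t:=L_t[u^{-1}]^\wedge_p/L_t,\qquad \Pb_t:=P_t/p,\qquad M_t:=P_t[1/p]/P_t. $$
The modules $\Pb_t$ and $M_t$ interpolate $M_1^1$ and $M_0^2$. We write $\delta\colon H^sP_t\to H^{s+1}L_t$ for the connecting homomorphism, and likewise modulo $p^r$.

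We shall use the integers
\begin{gather*}
b_0=a_0=1,\qquad b_n=p^{n-1}(p+1),\quad a_n=b_n-1\quad(n\ge1),\\
B_{-1}=-1,\qquad B_n=b_0+\cdots+b_n\quad(n\ge0).
\end{gather*}
Note that $b_{n+1}=(p-1)B_n+2$ for $n\ge0$, and that $B_n\equiv2\bmod p$ for $n\ge1$. Every $t\in T$ has a unique expansion
$$ -t=\sum_{n\ge0}\eps_nb_n,\qquad 0\le\eps_0\le p,\quad 0\le\eps_n\le p-1\ \ (n\ge1). $$
We call $(\eps_0,\eps_1,\dots)$ the \emph{digits} of $t$. Define $J_n$ and $m_n$ by
$$ J_n=\eps_0b_0+\cdots+\eps_nb_n,\qquad t=m_n(p+1)-J_n. $$
Then $m_n=sp^n$ with $s\equiv-\eps_{n+1}\bmod p$, and $J_n\equiv k\bmod p$ for $n\ge1$. Let $\tau$ be the degree all of whose digits are $1$, and put $t^*:=\tau-t$. Then $k(t^*)=2-k$.

\begin{prop}[Gross-Hopkins duality]\label{prop:dual}
We have $H^sL_t\cong(H^{3-s}M_{t^*})^\vee$ and $H^s(L_t/p)\cong(H^{3-s}\Pb_{t^*})^\vee$.
\end{prop}

\begin{proof}
The module $\Omega^1_{E_0/\WW}$ is $\pi_4E$ twisted by a power of the determinant \cite{GH}, \cite{Strickland}. Over $\GG_2^1$ the twist has finite order, so this module is $L_t$ for some $t$ with $k=2$. The action of $\FF_{p^2}^\times$ on $du$ gives $t\equiv-1\bmod p+1$, so $t=\tau$. The trace of the residue therefore identifies $L_t$ with $M_{t^*}^\vee$. Finally, $\GG_2^1$ is a compact $p$-adic Lie group of dimension $3$ without $p$-torsion, whose adjoint action has determinant one. It is thus an orientable Poincar\'e duality group \cite{SW}.
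\end{proof}

\section{$H^*M_1^1$}\label{sec:M11}

The \emph{order} of a cochain with values in $\Pb_t$ is the order of its pole at $u=0$. Filtering by order gives the $v_1$-BSS. Its input is
$$ H^*(L_*/\mm)=\FF_p\{v_2^m\}_{m\in\ZZ_p}\otimes\FF_p\{1,h_0,h_1,g_0,g_1,h_0g_1\}, $$
where the six generators have bidegrees $(s,t)=(0,0)$, $(1,1)$, $(1,-1)$, $(2,1)$, $(2,-1)$, $(3,0)$ \cite[Sec.~2]{Behrens}. Each bidegree has dimension at most one. The class $h_0$ is represented by $t_1$, and $h_1$ by the first of the cochains
$$ \eta_0=v_2^{-1}t_1^p,\qquad \eta_1=v_2^{-1}t_1,\qquad \eta_n=2v_2^{-p^{n-1}}t_1\quad(n\ge2). $$
Put $K_1=p$, and $K_n=b_n+B_{n-2}$ for $n\ge2$.

\begin{thm}[{\cite{Shimomura}; see \cite[Sec.~3]{Behrens}}]\label{thm:M11}
The finite $v_1$-towers in $H^*\Pb_*$ are as follows. Here $m=sp^n$ with $s\in\ZZ_p$, the congruences are modulo $p$, and the degree is $t=m(p+1)-J$.
$$
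\begin{array}{lllll}
\text{class}&\text{condition}&\text{range}&\text{leading coefficient}&\text{order}\\ \hline
X_n\in H^0& s\not\equiv0&1\le J\le a_n&v_2^m&J\\
Y_n\in H^1& s\not\equiv0,-1&0\le J\le B_n&v_2^mh_0&J+1\\
Z_n\in H^1& n\ge1&a_{n-1}<J\le K_n&v_2^m\eta_{n-1}&J-a_{n-1}\\
G_n\in H^2& s\not\equiv-1&B_{n-1}<J<B_n&v_2^*g_0\text{ or }v_2^*g_1&J-B_{n-1}
\end{array}
$$
If $J$ exceeds the top of its range by $j>0$, the corresponding leading term supports a $v_1$-BSS differential whose target has order $j$. There are no other differentials. There are four infinite towers: $X_\infty=v_1^{-J}$ and $Y_\infty=v_1^{-J-1}h_0$ in degree $-J$, and classes in $H^2$ and $H^3$ of orders $J$ and $J+1$ in degree $\tau-J$.
\end{thm}

The cited statement concerns $\GG_2$ and integers $m$. By (\ref{eq:split}), passing to $\GG_2^1$ removes an exterior factor on $\zeta$. Each differential takes place in a finite subquotient, so the formulas persist for $m\in\ZZ_p$. They account for all classes except $1$, $h_0$, $v_2^{1/(p-1)}g_1$, and $v_2^{1/(p-1)}h_0g_1$, which give the infinite towers.

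We call $n$ the \emph{level} of a class. In degree $t$, a class of level $n$ must have $(m,J)=(m_n,J_n)$. The conditions on $X_n$, $Y_n$, $G_n$ then read $\eps_{n+1}\ne0$, $\eps_{n+1}\ge2$, $\eps_{n+1}\ne1$. If $\eps_n\ge2$, there are no classes of level $n$.

We fix a representative for the top of each finite tower and use its $v_1$-multiples as a basis. The same differentials compute $H^*(L_t/p)$. It is the \emph{product} of the lines spanned by the images under $\delta$ of the classes of finite level, and by the following $v_1$-periodic classes:
\begin{equation}\label{eq:periodic}
\begin{array}{ll}
v_1^t\in H^0\quad(t\in\ZZ_{\ge0}),& v_1^{t-1}h_0\in H^1\quad(t\in\ZZ_{>0}),\\
\text{one class in }H^2\quad(t^*\in\ZZ_{\le0}),\quad&\text{one class in }H^3\quad(t^*\in\ZZ_{<0}).
\end{array}
\end{equation}
The infinite towers span the kernel of $\delta$.

Say that $t$ has \emph{finite type} if it lies in $2\tau+\ZZ$ or $-\tau+\ZZ$. Equivalently, its digits are eventually $2$ or eventually $p-2$. Such degrees are dense and stable under $t\mapsto t^*$. For them $H^*\Pb_t$ is finite, and $\delta$ is an isomorphism modulo $p$, hence integrally.

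\begin{lem}\label{lem:order}
Fix $t$ and $n\ge1$, and suppose that $J:=J_n\le B_n$.
\begin{enumerate}
\item[(a)] Classes of level $>n$ in $H^2\Pb_t$ have order $>J+2$. Those in $H^1\Pb_t$ have order $>J$, except for $Z_{n+1}$ when $\eps_{n+1}=0$ and $J>a_n$.
\item[(b)] A $1$-coboundary of order $\le J$ is $df$ with $f$ of order $\le J+a_n$.
\item[(c)] Suppose $\eps_{n+1}\ne1$. A $2$-coboundary of order $\le j\le b_n$ is $dy$, where either $y$ has order $\le j+B_{n-1}+1$, or $J>K_n$ and $y$ has order $J-a_{n-1}$. If $n=1$ and $j=J=p$, then $y$ can be taken of order $\le p$.
\end{enumerate}
\end{lem}

\begin{proof}
We compute orders modulo $b_{n+1}$. In (a), the classes in $H^2$ have order congruent to $J-B_n\le0$, hence at least $J+b_{n+1}-B_n$. The classes in $H^1$ other than $Z_{n+1}$ have order congruent to $J+1$, and $Z_{n+1}$ has order $J_{n+1}-a_n$.

For (b) and (c), take a primitive of minimal order. If its order exceeds the given bound on the coboundary, its leading term supports a differential whose target satisfies that bound.

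In (b), sources of level $>n$ have targets of order congruent to $J+1$, which is too large. The remaining differentials have length at most $a_n$.

In (c), sources of level $<n$ give differentials of length at most $B_{n-1}+1$. Sources of type $Y_i$ with $i\ge n$, or $Z_i$ with $i\ge n+2$, have targets of order congruent to $J-B_n$, hence larger than $b_n$. A source of type $Z_{n+1}$ has a target of order at least $2b_{n+1}-K_{n+1}>b_n$, because $\eps_{n+1}\ne1$. This leaves type $Z_n$ at $(m_n,J)$. If $n=1$ and $j=J=p$, a source of level $0$ would also have to lie at $(m_1,p)$. This is impossible, since $p\mid m_1$.
\end{proof}

\section{Logarithmic cochains}\label{sec:log}

Let $\mathcal R$ be the ring of Laurent series $f=\sum c_ju^j$ over $\WW[1/p]$ such that $\nu(c_j)+j/2\to\infty$ as $|j|\to\infty$. For $0<\rho<1$ put
$$ w_\rho(f)=\inf_j\,(\nu(c_j)+\rho j)\ge-\infty, $$
so that $w_\rho(ff')\ge w_\rho(f)+w_\rho(f')$. The group $\GG_2$ acts continuously on $\mathcal R$ and preserves $w_{1/2}$. We extend $w_\rho$ to $L_t\otimes_{E_0}\mathcal R$ using any generator of $L_t$. Taking principal parts gives an equivariant map $L_t\otimes\mathcal R\to P_t[1/p]$, which we suppress from the notation.

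A series is \emph{integral} if its principal part lies in $P_t$. It has \emph{order} $\le j$ if the coefficients of $u^i$ for $i<-j$ lie in $p\WW$. This makes sense for non-integral series too, as does the notion of leading term. Directly from the definitions:
\begin{itemize}
\item If $w_\rho(f)\ge-\rho j$, then $f$ has order $\le j$ and $f/p$ has order $\le j+1/\rho$. If also $\rho j\le1$, then $f$ is integral.
\item If $w_\rho(f)\ge r$ for an integer $r$, the principal part of $f$ is divisible by $p^{r+1}$.
\end{itemize}
We always lift mod $p$ cochains to Laurent polynomials with the same pole order. If $y$ is such a lift, of order $\le j$, then $dy/p$ has order $\le j+2$.

By \cite[Sec.~5]{MRW} (see also \cite[Sec.~2]{PV}) there are units $x_n\in E_*$ with $x_0=v_2$, $x_1=v_2^p$, and $x_n\equiv x_{n-1}^p\bmod u^{a_n-p}$ for $n\ge2$, such that
\begin{equation}\label{eq:MRW}
gx_n/x_n\equiv1+v_1^{a_n}\eta_n(g)\mod(p,u^{a_n+1}).
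\end{equation}
Put $f_n=\log(x_n/x_{n-1}^p)$ and $\xi=\sum_{n\ge2}p^{-n}f_n$. Define $\mathcal R$-valued $1$-cocycles
$$ \alpha(g)=p^{-1}\log(gv_1/v_1),\qquad \lambda(g)=\log(gv_2/v_2)+g\xi-\xi. $$

\begin{lem}\label{lem:lambda}
For all $n\ge0$, the coefficients of $u^0,\dots,u^{a_n}$ in the power series $p^n\lambda-v_1^{a_n}\eta_n$ lie in $p\WW$.
\end{lem}

\begin{proof}
We have $p^n\lambda(g)=\log(gx_n/x_n)+\sum_{i>n}p^{n-i}(gf_i-f_i)$. The first term has the required form by (\ref{eq:MRW}). We have $f_1=0$, and for $i\ge2$ both $f_i$ and $gf_i$ are logarithms of elements of $1+\mm^{a_i-p}$. The relevant coefficients of the $i$th summand therefore have valuation at least $a_i-p-a_n+n-i\ge1$.
\end{proof}

Fix $m\in\ZZ_p$ and $J\ge0$, and put
$$ e=v_2^m\exp(m\xi)\,v_1^{-J},\qquad \chi=m\lambda-pJ\alpha. $$
Then $ge=e\exp\chi(g)$. Attach to $g$ the point $(\alpha(g),\lambda(g))$ of the $(x,y)$-plane over $\mathcal R$. A constant $s$-form $\omega$ defines a homogeneous cochain
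$$ (g_0,\dots,g_s)\longmapsto e\int\exp(my-pJx)\,\omega, $$
where we integrate termwise over the affine simplex spanned by the points attached to the $g_i$. The cocycle identities for $\alpha$ and $\lambda$ make this cochain equivariant. Let $A$, $\Lambda$, $C$ be the cochains defined by $dx$, $dy$, $dx\wedge dy$. In inhomogeneous form,
\begin{gather*}
A(g)=e\,\alpha(g)\sum_{i\ge0}\frac{\chi(g)^i}{(i+1)!},\qquad
\Lambda(g)=e\,\lambda(g)\sum_{i\ge0}\frac{\chi(g)^i}{(i+1)!},\\
C(g,h)=e\,\bigl(\alpha(g)\lambda(gh)-\lambda(g)\alpha(gh)\bigr)\sum_{i,j\ge0}\frac{\chi(g)^i\chi(gh)^j}{(i+j+2)!}.
\end{gather*}
The series converge because $w_{1/2}(\chi)\ge1/2$. Stokes' formula gives the exact identities
\begin{equation}\label{eq:Koszul}
de=m\Lambda-pJA,\qquad dA=-mC,\qquad d\Lambda=-pJC,\qquad dC=0.
\end{equation}
Our task is to find the integral structure on this Koszul complex.

\begin{lem}\label{lem:est}
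Suppose that $p^n\mid m$.
\begin{enumerate}
\item[(a)] The leading terms of $e$, $A$, $p^n\Lambda$ are $v_2^m/v_1^J$, $v_2^mt_1/v_1^{J+1}$, $v_2^m\eta_n/v_1^{J-a_n}$. The cochain $C$ has order $\le J$, and $p^nC$ has order $\le J-a_n$ if $n\ge1$. The cochains $A/p$ and $\Lambda/p$ have order $\le J+3$.
\item[(b)] If $J\le B_n$, then $e$, $A$, $p^n\Lambda$, $p^nC$ are integral. If $n\ge1$ and $J\le a_n$, so are $p^{n-1}\Lambda$ and $p^{n-1}C$. In these ranges, multiplication by $v_1^N$ takes each of these cochains to its counterpart for $(m,J-N)$, modulo $pN$.
\item[(c)] Let $i\ge n\ge1$ and $s\in\ZZ_p$. Multiplication by $x_i^s$ is an equivariant isomorphism on the part of $\Pb_*$ of order $\le a_i$. Modulo $p$ it takes the following cochains to their counterparts for $(m+sp^i,J)$: $p^n\Lambda$ if $J\le B_n$; $p^{n-1}\Lambda$ and $p^{n-1}C$ if $J\le a_n$; and $A$ if $J\le a_n$ and $i>n$.
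\item[(d)] If $J=1$, then $\Lambda/p$ is integral of order $\le1$. If $J=0$, then $C/p$ is integral of order $\le1$, and $v_2^{-m}C/p$ is independent of $m$ modulo $p$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $1/(2a_n)\le\rho\le\min(1/a_n,1/2)$ and $w=w_\rho$. By Lemma~\ref{lem:lambda}, the coefficient of $u^j$ in $\lambda$ has valuation $\ge1-i$ whenever $j<a_i$. Since $a_{i+1}\ge pa_i$, we get
$$ w(p^n\lambda-v_1^{a_n}\eta_n)\ge\rho(a_n+1),\qquad w(\alpha-t_1/v_1)\ge0,\qquad w(\chi)\ge1/2. $$
Also $w(\exp(m\xi)-1)>0$. Indeed, the factors of $\exp(m\xi)$ coming from $f_i$ with $i\le n$ lie in $1+uE_0$, while $w(p^{n-i}f_i)\ge1$ for $i>n$.

For $i\ge1$ we have $\nu((i+2)!)\le(i-1)/2$. Hence the sums in $A$, $\Lambda$, $C$ differ from their constant terms by series with $w>0$. For the same reason, changing $\chi$ by $\chi'$ with $w(\chi')\ge1/2$ changes these sums by series with $w\ge w(\chi')$.

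For $n\ge1$ we can write $v_1^{a_n}\eta_n=\mu t_1/v_1$, where $\mu$ is independent of $g$ and $w(\mu)=\rho(a_n+1)$. We may then replace $p^n\lambda$ by $p^n\lambda-\mu\alpha$ in the determinant defining $p^nC$. Altogether,
\begin{equation}\label{eq:bounds}
w(e)\ge-\rho J,\quad w(A)\ge-\rho(J+1),\quad w(p^n\Lambda),\,w(p^nC)\ge-\rho(J-a_n),
\end{equation}
except that for $n=0$ we only have $w(C)\ge-\rho J$. The first three inequalities become strict when the stated leading terms are subtracted. This proves (a), the bounds on $C$, $A/p$, $\Lambda/p$ coming from the case $n=0$.

For (b) take $\rho=1/(2a_n)$ and note that $B_n+1\le2a_n$. Integrality follows from (\ref{eq:bounds}). Replacing $J$ by $J-N$ changes $\chi$ by $pN\alpha$. The error is thus $pN$ times a series satisfying (\ref{eq:bounds}) with $J-N+1\le J$ in place of $J$.

The first assertion of (c) follows from (\ref{eq:MRW}). For the rest take $\rho=1/a_n$. After division by $x_i^s$, the change of $m$ alters $\chi$ by $sp^i\lambda$ and multiplies $e$ by $\exp(s\sum_{j>i}p^{i-j}f_j)$. So the errors satisfy (\ref{eq:bounds}) improved by $1+i-n$, which suffices in each case.

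In (d), each of $\Lambda$ and $C$ is an $L_t$-valued cochain plus a series with $w_{1/2}>0$. This gives integrality and the bound on the order. If $J=0$ then $\chi=m\lambda$. Since $w_{2/3}(\lambda)\ge2/3$ and $w_{2/3}(\alpha)\ge-2/3$, a change of $m$ alters $v_2^{-m}C$ by a series with $w_{2/3}\ge2/3$. Its principal part is divisible by $p^2$.
\end{proof}

We use the reductions of the elements $e$ as the towers $X_n$. Two further divisibilities are needed. The first relates neighboring Koszul complexes in the same degree.

\begin{lem}\label{lem:Theta}
For each $n\ge1$ there is $\kappa_n\in\ZZ_p$ with the following property. Let $m=sp^n$ with $s\equiv-1\bmod p$, and let $0\le J\le a_n$. Use primes for the cochains attached to $(m',J')=(m+p^n,J+b_{n+1})$. There are integral cochains $f$ and $\Theta$ such that
$$ p^{n+1}\Lambda'=2A+\kappa_np^{n-1}\Lambda+df+p\Theta, $$
and $\Theta$ has leading term $v_2^{m'}\eta_n/v_1^{J'-a_n}$. Modulo $p$ and coboundaries, the formation of $\Theta$ commutes with multiplication by $v_1^p$.
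\end{lem}

\begin{proof}
First take $m'=0$ and $J=a_n$, so that the digits are $(p,p-1,\dots,p-1,0,1,0,\dots)$. By (\ref{eq:Koszul}) and Lemma~\ref{lem:est}, the cochains $p^{n+1}\Lambda'$, $2A$, $p^{n-1}\Lambda$ are cocycles modulo $p$. The first two have the same leading term, so their difference has order $\le J$. By Lemma~\ref{lem:order}(a), the only basis class in $H^1$ of order $\le J$ is $Z_n$, which is represented by $p^{n-1}\Lambda$. This gives $\kappa_n$ and $f$ modulo $p$. By Lemma~\ref{lem:order}(b) we may take $f$ of order $\le2a_n$.

Now use Lemma~\ref{lem:est}(c) with $i=n+1$ to change $m$, and Lemma~\ref{lem:est}(b) to lower $J$. We obtain the congruence in general, with $f$ of order $\le J+a_n$. Then $\Theta-p^n\Lambda'$ has order $\le J+a_n+2<J'-a_n$, which gives the leading term. The last assertion follows from Lemma~\ref{lem:est}(b).
\end{proof}

Put $\sigma=s+\kappa_nJ/2$. Combining the lemma with (\ref{eq:Koszul}) gives
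\begin{align}
d\Theta&=2\sigma p^{n-1}C-J'p^{n+1}C',\label{eq:dTheta}\\
d\bigl(e-\tfrac12pJf\bigr)&=\sigma p^n\Lambda-\tfrac12pJ\cdot p^{n+1}\Lambda'+\tfrac12p^2J\,\Theta.\label{eq:de}
\end{align}

\begin{lem}\label{lem:Gamma}
Let $n\ge0$, let $m=sp^n$ with $s\not\equiv-1\bmod p$, and let $0\le J<B_n$. There are an integral cochain $y$ of order $\le J$ and an integral cocycle $\Gamma_n$ such that
$$ p^nC=dy+p\Gamma_n. $$
For $n\ge1$ the order of $y$ is at most $J-a_{n-1}$. The formation of $y$ commutes with $v_1$ modulo $p$, and that of the class of $\Gamma_n$ commutes with $v_1^{p^r}$ modulo $p^r$. If $p\mid J$ and $J>B_{n-1}$, then $\Gamma_n$ reduces to a unit multiple of the basis class $G_n$.
\end{lem}

\begin{proof}
For $n=0$ take $y=0$. For $n\ge1$ start with $J=B_n-1$, whose digits are $(0,1,\dots,1)$. The cocycle $p^nC$ has order $\le B_{n-1}$. In $H^2$ there are no classes of level $<n$, and all other classes have larger order. So $p^nC$ is a coboundary modulo $p$. Lemma~\ref{lem:order}(c) gives a primitive $y$ of order $\le J-a_{n-1}$, since $2B_{n-1}+1\le J-a_{n-1}$. For smaller $J$ use the $v_1$-multiples of $y$. Changing the lift of $y$ changes $\Gamma_n$ by a coboundary, so the compatibilities follow from Lemma~\ref{lem:est}(b).

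It remains to identify $\Gamma_n$. Let $J^\circ=0$ if $n=0$, and $J^\circ=p$ if $n=1$. For $n\ge2$ let $J^\circ=2B_{n-1}+p-4$, with digits $(p-2,2,\dots,2)$. In all cases $p\mid J^\circ$. We claim that at $J=J^\circ$ the class of $p^{n-1}C$ in $H^2\Pb_t$ is nonzero.

First choose $m$ so that all digits after $\eps_n=0$ equal $2$. In degree $t^*$ the group $H^0$ is spanned by $X_n$, the digit in position $n+1$ is $p-1$, and $B_n-J^\circ$ is prime to $p$. By (\ref{eq:Koszul}), $d_1X_n$ has the leading term of $Y_n$, up to a unit. Hence $H^0M_{t^*}=\ZZ/p$, and by duality $H^2P_t\cong H^3L_t=\ZZ/p$. So $d_1$ is nonzero on $H^1\Pb_t$. That group is spanned by $A$ and, if $n\ge1$, by $p^{n-1}\Lambda$. On both, $d_1$ is a multiple of $p^{n-1}C$. This proves the claim for this $m$.

For $n=0$ the claim for all $m$, and with it the lemma, now follows from Lemma~\ref{lem:est}(d). Let $n\ge1$, and suppose that $p^{n-1}C$ were a coboundary for some other $m$. By Lemma~\ref{lem:order}(c) it would have a primitive of order $\le a_n$, since for $n\ge2$ we have $J^\circ-a_{n-1}+B_{n-1}+1\le3B_{n-1}\le a_n$. Lemma~\ref{lem:est}(c) would transport this primitive to the first value of $m$. This proves the claim.

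At $J=J^\circ$ the cochain $y$ is a cocycle modulo $p$. By its order, it is cohomologous to a multiple of $p^{n-1}\Lambda$, and so $d_1y=0$ because $p\mid J^\circ$. Thus $\Gamma_n$ is cohomologous to $p^{n-1}C$ modulo $p$, and is nonzero.

Finally, the largest multiple of $p$ in the range is $J=B_n-2$, with digits $(p,0,1,\dots,1)$. There $G_n$ is the only class in $H^2$ of order $\le J+2$, so $\Gamma_n$ is a multiple of it. Multiplying down to $J^\circ$ shows that the multiple is nonzero.
\end{proof}

\section{The $v_0$-Bockstein spectral sequence}\label{sec:BSS}

We first describe the module in terms of which the answer is stated.

\begin{defn}\label{defn:R}
Let $t\in T$. Call a position $n$ \emph{empty} if $\eps_n=0$, or if $n=0$ and $\eps_0=1$. A \emph{gap} is a maximal interval of empty positions, except that when $\eps_0=0$ the interval containing $0$ is not counted. Let $c(\gamma)\le\infty$ be the length of a gap $\gamma$. For finite $\gamma$, let $i(\gamma)\le\infty$ be the number of consecutive digits $1$ immediately after it. If these are followed directly by a gap $\gamma'$, we say that $\gamma$ is \emph{linked} to $\gamma'$.

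The $\ZZ_p$-module $R(t)$ has a generator $z_\gamma$ for each finite gap, and relations
\begin{align*}
p^2k(k-2)\,z_\gamma&=0,\tag{R1}\\
p^{i(\gamma)}k\,z_\gamma&=p^{c(\gamma')}(k-2)\,z_{\gamma'}&&\text{if $\gamma$ is linked to $\gamma'$,}\tag{R2}\\
p^{i(\gamma)+1}k\,z_\gamma&=0&&\text{if $\gamma$ is linked to no gap,}\tag{R3}\\
p^{c(\gamma)}(k-2)\,z_\gamma&=0&&\text{if no gap is linked to $\gamma$.}\tag{R4}
\end{align*}
The right side of (R2) is zero if $\gamma'$ is infinite. We write $\widehat R(t)$ for the quotient of $\prod_\gamma\ZZ_pz_\gamma$ by the closed span of these relations, and $R(t)^\vee=\mathrm{Hom}(R(t),\QQ_p/\ZZ_p)$.
\end{defn}

A gap ends at position $n$ exactly when $X_n$ occurs in degree $t$. There is an infinite gap exactly when $t\in\ZZ_{<0}$.

\begin{lem}\label{lem:dict}
The class $G_n$ occurs in degree $t$ if and only if a gap $\gamma$ of $t^*$ ends at $n$. In terms of the digits of $t$:
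\begin{enumerate}
\item[(a)] $i(\gamma)$ is the number of consecutive zeros after position $n$. The gap $\gamma$ is linked to some $\gamma'$ exactly when these zeros are followed by a run of ones, and $c(\gamma')$ is the length of that run.
\item[(b)] For $n\ge1$, we have $c(\gamma)=1$ exactly when $Z_n$ occurs. If $\eps_n=0$, then $c(\gamma)=1$ and no gap is linked to $\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $-t^*=\sum(1-\eps_n)b_n$. So $J_n\le B_n$ if and only if $J_n(t^*)\le B_n$, and then $J_n(t^*)=B_n-J_n$. In that case the subsequent digits $0$ and $1$ are interchanged, up to the first digit $\ge2$, which remains $\ge2$. This gives the first assertion and (a).

For (b), $c(\gamma)=1$ means $B_n-J_n>a_{n-1}$, that is, $J_n\le K_n$. If $\eps_n=0$ then $J_n(t^*)>B_{n-1}$, whereas a link to $\gamma$ would force $J_n(t^*)\le B_{n-1}$.
\end{proof}

Call $t$ \emph{sparse} if $p\mid k$, $\eps_0\ne0$, and every digit adjacent to a zero is at least $2$. If $k=0$ and $t\ne0$, the digits of $t$ are
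\begin{equation}\label{eq:k0}
(\eps_0,\ p-\eps_0,\ \eps_0-1,\ p-\eps_0,\ \eps_0-1,\ \dots),
\end{equation}
so $t$ is sparse.

\begin{lem}\label{lem:sparse}
If $t$ is sparse, then $p$ annihilates $R(t)$ and $R(t^*)$. The module $R(t)$ has finite exponent for every $t\ne\tau$.
\end{lem}

\begin{proof}
For sparse $t$, the gaps of $t$ have length one and there are no links, so (R4) applies. The gaps of $t^*$ have $i=0$ by Lemma~\ref{lem:dict}, so (R3) applies. The last assertion follows from this, (R1), and $R(0)=0$.
\end{proof}

We begin with the differentials from $H^1$ to $H^2$.

\begin{prop}\label{prop:G}
Suppose that $p\mid k$ and $t\ne0$. There are integral cochains lifting a basis of $H^1\Pb_t$ whose coboundaries are combinations of the $\Gamma_n$. These combinations form a presentation of $R(t^*)$, and the torsion subgroup of $H^2P_t$ is $R(t^*)$.
\end{prop}

\begin{proof}
For $n\ge1$ we have $p\mid J_n$, so Lemma~\ref{lem:Gamma} lifts every $G_n$. Suppose that $n\ge1$ and that $(m,J)=(m_n,J_n)$ has $J\le B_n$. Since no $B_i$ is divisible by $p$, there is a unique $\ell\le n$ with $B_{\ell-1}<J<B_\ell$, and $(m,J)=(m_\ell,J_\ell)$. Below, $y$ is the cochain of Lemma~\ref{lem:Gamma} at level $\ell$. We list a cochain with the leading term of each basis class, up to a unit.

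\emph{The classes $Y_n$.} For $1\le n<\infty$ we have
\begin{equation}\label{eq:r1}
d(A+mp^{-\ell}y)\doteq p^{n-\ell+1}\Gamma_\ell.
\end{equation}
If $Y_0$ occurs then $J_0=1$, and we use the cocycle $de/p$. For $Y_\infty$ we use the cocycle $A$.

\emph{The classes $Z_n$ with $\eps_n=0$.} Here $\ell$ is $n-1$ or $n$, and
\begin{align}
d(p^{n-1}\Lambda+pJy)&=-p^2J\,\Gamma_{n-1}&&\text{if }\ell=n-1,\label{eq:r2}\\
d(p^{n-1}\Lambda+Jy)&=-pJ\,\Gamma_n&&\text{if }\ell=n,\ \eps_{n+1}\ne1.\label{eq:r3}
\end{align}
If $\ell=n$ and $\eps_{n+1}=1$, we use the cocycle $de/p$.

\emph{The classes $Z_{n+1}$ with $\eps_{n+1}=1$.} Here $n\ge1$, $i:=n-\ell\ge1$, and $\sigma$ is a unit. If $\eps_{n+2}\ne1$, let $y'$ be the cochain of Lemma~\ref{lem:Gamma} for $(m',J')$ at level $n+1$. Otherwise let $y'=-p^{n+1}A'/m'$, so that $dy'=p^{n+1}C'$. By (\ref{eq:dTheta}),
\begin{equation}\label{eq:r4}
d(\Theta-2\sigma p^{i-1}y+J'y')=
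\begin{cases}
2\sigma p^i\Gamma_\ell-pJ'\,\Gamma_{n+1},&\eps_{n+2}\ne1,\\
2\sigma p^i\Gamma_\ell,&\eps_{n+2}=1.
\end{cases}
\end{equation}

We now compare with $R(t^*)$, for which $k(t^*)$ is a unit and $k(t^*)-2=-k$. Consider $\Gamma_n$ with $n\ge1$. If $\eps_{n+1}\ge2$, then (\ref{eq:r1}) imposes $p\Gamma_n=0$. If $\eps_{n+1}=0$, then $\nu(J_n)=\nu(k)$, because $p^{n+1}\mid m_n$ and $0<J_n<p^{n+1}$. In both cases we may replace $J_n$ by $k$ in the coefficients of $\Gamma_n$. Moreover one of (\ref{eq:r1})--(\ref{eq:r3}) implies (R1), and (\ref{eq:r2}) is an instance of (R1).

By Lemma~\ref{lem:dict}, (\ref{eq:r1}) is (R3), and (\ref{eq:r4}) is (R2) modulo (R1). Relation (\ref{eq:r3}) is (R4) for the gaps of length one with $n\ge1$; the other gaps of length one with $n\ge1$ are targets of links, as in (\ref{eq:r4}). For longer gaps, (R4) follows from (R1). For $\Gamma_0$ we have $\nu(k)=i(\gamma)$, so its relations (R4) and (R1) follow from (\ref{eq:r1}), or from $p$ times (\ref{eq:r4}). The units are removed by rescaling the generators successively.

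For the last assertion, complete our cochains to a topological basis of the integral $1$-cochains. Do this by adjoining coboundaries, and lifts of a basis of the mod $p$ cochains modulo cocycles. The coboundaries of these last lifts, together with the $\Gamma_n$, are independent modulo $p$. As $R(t^*)$ has finite exponent, the cokernel of $d$ on $1$-cochains is the sum of $R(t^*)$ and a torsion free module.
\end{proof}

This argument did not use the value of $\kappa_n$, and duality now determines it.

\begin{lem}\label{lem:kappa}
We have $\kappa_n\equiv1$, and hence $2\sigma\equiv J-2$, modulo $p$.
\end{lem}

\begin{proof}
Choose $t$ with $k\equiv2\bmod p$, with $\eps_0,\dots,\eps_{n-1}\ge2$, and with subsequent digits $0,1,2,2,\dots$. Then $R(t)=\ZZ/p^2$. By Proposition~\ref{prop:G} for $t^*$ and duality, $H^0M_t$ is not killed by $p$. Its $p$-torsion is spanned by $X_n$, so $d_1X_n=0$. On the other hand, $p^{n+1}\Lambda'$ is congruent modulo $p$ to a multiple of $de'$. So (\ref{eq:de}) gives $d_1X_n=\sigma Z_n$. Thus $0\equiv\sigma\equiv\kappa_n-1$.
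\end{proof}

We turn to the differentials from $H^0$ to $H^1$. For a gap $\gamma$ ending at $n$, write $(m,J)=(m_n,J_n)$, $c=c(\gamma)$, and $i=i(\gamma)$. For an infinite gap take $n=\infty$, $(m,J)=(0,-t)$, and $i=0$.

\begin{prop}\label{prop:X}
Suppose that $p\nmid k-2$. For each gap $\gamma$ there are a lift $e_\gamma\in P_t$ of $X_n$ and integral $1$-cochains $V_\gamma$, $W_\gamma$ such that, up to a unit in each term,
\begin{equation}\label{eq:Phi}
de_\gamma=p^cV_\gamma+
\begin{cases}
pJ\,W_\gamma,&i=0,\\
pJ\,V_{\gamma'}+p^2J\,W_\gamma,&i=1\text{ and $\gamma$ is linked to }\gamma',\\
p^2J\,W_\gamma,&\text{otherwise.}
\end{cases}
\end{equation}
Here $V_\gamma$ is omitted if $0\in\gamma$, and $W_\gamma$ is omitted if $i\ge1$ and $J>B_{n-1}$. The remaining cochains reduce to cocycles with linearly independent classes. Moreover $H^0M_t\cong\widehat R(t)^\vee$, with an additional summand $\ZZ_p/pk$ if $t\in\ZZ_{<0}$.
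\end{prop}

\begin{proof}
If $0\notin\gamma$, let $\ell$ be the position preceding $\gamma$. Put $V_\gamma=p^\ell\Lambda+pJy$, where $y$ is given by Lemma~\ref{lem:Gamma} at level $\ell$ if $J<B_\ell$, and $y=0$ otherwise. It has the leading term of $Z_{\ell+1}$. The coboundary $dV_\gamma$ is divisible by $pJ$, and by $p^2J$ if $J<B_\ell$.

In the formulas below we substitute $p^n\Lambda=p^cV_\gamma-p^{c+1}Jy$ and absorb the second term into $W_\gamma$. If $0\in\gamma$, then $J=1$ and we absorb all of $p^n\Lambda=p^c(\Lambda/p)$ into $W_\gamma$. This is possible because $\eps_0=\eps_1=1$ would force $k\equiv2$, so that $i\ge1$ implies $c\ge2$. The absorbed cochains have order $\le J$ and will not affect leading terms.

\emph{Case $i=0$.} Take $e_\gamma=e$ and use (\ref{eq:Koszul}). Then $W_\gamma\doteq A$ has the leading term of $Y_n$.

In the other cases we start from (\ref{eq:de}), where $\sigma$ is a unit by Lemma~\ref{lem:kappa}. If $J>B_{n-1}$, then $c=1$ and no gap is linked to $\gamma$. In that situation we absorb the final term $p^2JW_\gamma$ into $V_\gamma$, which does not change $V_\gamma$ modulo $p$.

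\emph{Case $\eps_{n+1}=1$, $\eps_{n+2}=0$.} We have $p^{n+1}\Lambda'=V_{\gamma'}-pJ'y'$, so $W_\gamma\doteq\Theta+J'y'$. To find the leading term of $y'$, we may vary $J$ with $m$ fixed. Choose $J\equiv2\bmod p$ with $B_{n-1}<J\le a_n$. Then $\sigma\equiv0$, and (\ref{eq:dTheta}) shows that $\Theta+2y'$ is a cocycle modulo $p$. But $J'>K_{n+1}$, so the leading term of $\Theta$ supports a $v_1$-BSS differential. It must therefore cancel against that of $2y'$. For the original $J$, the leading term of $\Theta+J'y'$ is then $1-J/2$ times that of $\Theta$. So $W_\gamma$ is detected by $Z_{n+1}$.

\emph{Case $\eps_{n+1}=1$, $\eps_{n+2}\ne0$.} Now $s'=m'/p^{n+1}$ is a unit and $s'p^{n+1}\Lambda'=de'+pJ'A'$. Adding a multiple of $pJe'$ to our lift gives $W_\gamma\doteq\Theta-(J'/s')A'$. If $p\mid J$, this is detected by $Z_{n+1}$. If $p\nmid J$ and $\eps_{n+2}\ge2$, it is detected by $Y_{n+1}$.

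Suppose finally that $p\nmid J$ and $\eps_{n+2}=1$, so that $s'\equiv-1$. Use double primes for $(m_{n+2},J_{n+2})$. Multiply $2A'-p^{n+2}\Lambda''$ by $v_1^{J+1}$ and apply Lemma~\ref{lem:Theta} to $(m',a_{n+1})$. This shows that, modulo coboundaries, $2A'-p^{n+2}\Lambda''$ has the leading term of $-\Theta$. Modulo $p$, the cochain $p^{n+2}\Lambda''$ is a coboundary if $\eps_{n+3}\ne0$, and is $V_{\gamma'}$ for the next gap if $\eps_{n+3}=0$. So, up to a multiple of $V_{\gamma'}$, the class of $W_\gamma$ is again detected by $(1-J/2)Z_{n+1}$.

Applying $d$ to (\ref{eq:Phi}) shows that each retained $W_\gamma$ is a cocycle modulo $p$. The basis classes detecting the various $V_\gamma$ and $W_\gamma$ are distinct, which gives independence.

Complete the $e_\gamma$ to a topological basis of $P_t$. The coboundaries of the added elements, together with the $V_\gamma$ and $W_\gamma$, are independent modulo $p$. Hence $H^0M_t$ is the kernel of the matrix (\ref{eq:Phi}) on $\bigoplus_\gamma\QQ_p/\ZZ_p$. An infinite gap contributes $\ZZ_p/pk$.

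For a finite gap we have $\nu(m)=n$ and $0<J<2p^n$. So $\nu(J)=\nu(k)$, unless $J=p^n$ and $\eps_{n+1}=p-1$. In that exceptional case $c=1$, the gap is involved in no link, and both (\ref{eq:Phi}) and Definition~\ref{defn:R} give $\ZZ/p$. Otherwise the coefficient of $W_\gamma$ imposes (R3) if $i=0$, and (R1) if $i\ge1$. The coefficient of $V_\gamma$ imposes (R2) or (R4), modulo (R1). The relations not yet listed follow from these, including those belonging to omitted cochains. The kernel is therefore the group of finitely supported solutions of (R1)--(R4), which is $\widehat R(t)^\vee$.
\end{proof}

\section{$H^*(\GG_2^1;L_t)$}\label{sec:L}

It remains to pass from $P_t$ to $L_t$. This takes some care, because $H^*\Pb_t$ is a direct sum and $H^*(L_t/p)$ is a product.

\begin{lem}\label{lem:bounded}
If $t\ne0,\tau$, then $H^*L_t$ has finite exponent.
\end{lem}

\begin{proof}
Suppose first that $t$ has finite type. Then $H^0M_t\cong R(t)^\vee$ is finite, by Proposition~\ref{prop:X} if $p\nmid k-2$, and by Proposition~\ref{prop:G} and duality otherwise. Hence $H^0L_t=H^1L_t=0$ and $H^3L_t\cong R(t^*)$.

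The Euler characteristic of $H^*(L_t/p)$ is unchanged by $t\mapsto t+1$, because that of $H^*(L_t/\mm)$ is zero. It vanishes at $2\tau$ and $-\tau$, where there are no classes. So $H^2L_t$ is finite, and therefore isomorphic to $H^0M_t$. Thus $H^*L_t$ has the exponent of $R(t)\oplus R(t^*)$.

In general $H^*L_t=\lim H^*(L_t/(p^r,u^D))$, where $p^r\mid D$. For $t'$ of finite type close to $t$, the module $L_t/(p^r,u^D)$ is the cokernel of the injection
$$ v_1^D\colon L_{t'-D}/p^r\to L_{t'}/p^r. $$
If $p^N$ kills $H^*L_{t'}$ and $H^*L_{t'-D}$, then $p^{4N}$ kills the cohomology of this cokernel. It suffices to bound $N$ along a cofinal set of pairs $(r,D)$.

If $k\ne0,2$, then (R1) does this. If $k=0$, obtain $t'$ by replacing all sufficiently late digits of (\ref{eq:k0}) by $2$. Take $D=b_j$, where $\eps_j$ is the smaller of the two repeating digits. Then $t'$ and $t'-D$ are sparse, so $N=1$. If $k=2$, modify $t^*$ in the same way and use a position of the larger repeating digit. Then the duals of $t'$ and $t'-D$ are sparse.
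\end{proof}

\begin{lem}\label{lem:H3}
If $p\mid k$ and $t\ne0$, then $H^3L_t\cong\widehat R(t^*)$, with an additional summand $\ZZ/p$ if $t^*\in\ZZ_{<0}$.
\end{lem}

\begin{proof}
A finite projective resolution computes $H^*L_t$ by a complex $\Pi$ of compact torsion free $\ZZ_p$-modules. After splitting off a contractible summand, we may assume that $\Pi/p=H^*(L_t/p)$. Let $F^1\to F^2$ be the free complex on the cochains of Proposition~\ref{prop:G} and the $\Gamma_n$. The map $\delta$ is realized by a chain map $\psi\colon F^*\to\Pi^{*+1}$.

Suppose $t^*\notin\ZZ_{<0}$. Then $\psi(F^1)$ is dense in $\Pi^2$, and the $\psi(\Gamma_n)$ reduce to a topological basis of $\Pi^3/p$. If there are infinitely many $\Gamma_n$, then $t^*\notin\ZZ$. Since $B_n-J_n\equiv-t^*\bmod b_{n+1}$, the numbers $B_n-J_n$ tend to infinity. By Lemma~\ref{lem:Gamma}, the class of $\Gamma_n$ modulo $p^r$ is then divisible by any given $v_1^D$ for large $n$. Hence $\delta\Gamma_n\to0$ in $H^3L_t$.

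We can therefore change $\psi$ by a chain homotopy so that $\psi(\Gamma_n)\to0$ in $\Pi^3$. This does not change $\psi$ modulo $p$, as both differentials are divisible by $p$. Now the $\psi(\Gamma_n)$ form a topological basis of $\Pi^3$, and $d\Pi^2$ is the closure of $\psi(dF^1)$. So $H^3L_t\cong\widehat R(t^*)$.

If $t^*=-J\in\ZZ_{<0}$, then $p\nmid J$ and $d_1X_\infty\doteq Y_\infty$ in degree $t^*$. These two classes are infinitely $v_1$-divisible, so they span the annihilator of the image of $\delta$. Dually, $d_1$ of the periodic class in $H^2(L_t/p)$ completes the $\delta\Gamma_n$ to a basis. This adds a summand $\ZZ_p\xrightarrow{p}\ZZ_p$ to the presentation.
\end{proof}

\begin{lem}\label{lem:H2}
If $p\nmid k-2$ and $t\ne0$, then $H^2L_t\cong R(t)^\vee$.
\end{lem}

\begin{proof}
If there is an infinite gap, discard its $e_\gamma$ and $W_\gamma$, which span the kernel of $\delta$ modulo $p$. Let $\Phi$ be the remaining matrix (\ref{eq:Phi}), regarded as a map between products of copies of $\ZZ_p$. The torsion of its cokernel is $R(t)^\vee$. A compact abelian $p$-group of finite exponent is a product of cyclic groups, and the multiplicities are determined by the Bockstein differentials. By Lemma~\ref{lem:bounded}, it suffices to show that the differentials out of $H^1(L_t/p)$ are those of $\Phi$. If there are finitely many gaps this follows by applying $\delta$, since $v_1^{t-1}h_0$ is a permanent cycle. So assume that there are infinitely many. Then $t,t^*\notin\ZZ$.

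\emph{Step 1: the classes $\delta V_\gamma$, $\delta W_\gamma$ tend to zero and satisfy no infinite linear relation.} The class of $V_\gamma$ is a $v_1$-multiple of its counterpart at $J=a_{\ell+1}$, where $Z_{\ell+1}$ is the class of least order. So $V_\gamma$ is a unit multiple of the basis class $Z_{\ell+1}$. In the same way, if $i=0$ then $W_\gamma$ is a combination of $Y_n$ and $V_\gamma$.

Suppose $i\ge1$. The formation of the class of $W_\gamma$ commutes with $v_1^p$. With $m$ fixed, raise $J$ by a multiple $D$ of $p$, as far as possible subject to $J+D\le a_{n-1}$ if $c\ge2$, or to $J+D<B_{n-1}$ if $c=1$. Since $t,t^*\notin\ZZ$, we have $D\to\infty$ with $n$. In the new degree, the digits in positions $2,\dots,n-2$ are all $p-1$, or those in positions $2,\dots,n-1$ are all $1$.

It follows that the only classes in $H^1$ of level between $3$ and $n$ in the new degree are $Z_{n-1}$ if $c\ge2$, and $Z_n$ if $c=1$. Multiplication by $v_1^D$ takes these to multiples of $V_\gamma$, and for large $n$ it kills the classes of level $\le2$. By Lemma~\ref{lem:order}(a) and the leading terms found in Proposition~\ref{prop:X}, classes of level $>n+1$ contribute only a multiple of $V_{\gamma'}$.

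So for all but finitely many $\gamma$, the class $W_\gamma$ is a nonzero combination of $Y_n$, $Y_{n+1}$, $Z_{n+1}$, modulo $V_\gamma$ and $V_{\gamma'}$. These supports are disjoint for different gaps. Any linear relation is therefore finite, and hence trivial.

\emph{Step 2: the differentials of $\Phi$ occur.} Suppose that $\Phi(\zeta)=p^r\zeta'$ for infinite vectors $\zeta$, $\zeta'$. We claim that $\sum\zeta_\gamma\,\delta e_\gamma$ lifts to $H^1(L_t/p^r)$, with Bockstein $\pm\delta\zeta'$ in $H^2(L_t/p)$. Put $r_0=\nu(k)+1$. By (R1) we only need $r\le r_0+1$.

If $r\le r_0$, the terms $pJV_{\gamma'}$ vanish modulo $p^r$. So every truncation of $\zeta$ defines a class in $H^1(L_t/p^r)$. This group is compact, and a limit point is the required lift.

If $r=r_0+1$, the truncation at $\gamma$ still defines a class in $H^1(L_t/p^{r_0})$. Its Bockstein in $H^2(L_t/p^2)$ is, up to sign, $p$ times the truncation of $\delta\zeta'$, plus possibly a multiple of $\delta V_{\gamma'}$. In the latter case $V_{\gamma'}=p^{n+1}\Lambda'+pJ'y'$ is a cocycle modulo $p^2$. As such it is divisible by $v_1^D$ whenever $p\mid D$ and $J'+D<B_{n+1}$. Since $B_{n+1}-J'\to\infty$, these error terms tend to zero. A limit point thus has Bockstein $\pm p\,\delta\zeta'$. It lifts modulo $p^{r_0+1}$, and the lift can be chosen with Bockstein $\pm\delta\zeta'$. This proves the claim.

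The classes $\delta e_\gamma$ form a topological basis of $H^1(L_t/p)$. By Steps 1 and 2 and induction on $r$, the two Bockstein spectral sequences have the same $r$-cycles in this degree.
\end{proof}

We can now state the complete answer.

\begin{thm}\label{thm:main}
For $t\in T$ with $t\ne0,\tau$, we have
$$
H^s(\GG_2^1;L_t)\cong
\begin{cases}
\ZZ_p/pk,&s=1,\ t\in\ZZ_{>0},\\
R(t)^\vee,&s=2,\\
\widehat R(t^*),&s=3,\ t^*\notin\ZZ_{<0},\\
\widehat R(t^*)\oplus\ZZ_p/p(k-2),&s=3,\ t^*\in\ZZ_{<0},\\
0,&\text{otherwise.}
\end{cases}
$$
The group $H^sL_0$ is $\ZZ_p$ for $s=0,3$, the group $H^sL_\tau$ is $\ZZ_p$ for $s=1,2$, and both vanish for all other $s$.
\end{thm}

\begin{proof}
The groups $H^*\Pb_0$ are spanned by $Y_\infty$ and $G_0$, which lift to the integral cocycles $A$ and $\Gamma_0$. Duality then gives $H^*L_\tau$. Since $H^*(L_0/p)$ is spanned by $1$ and $\delta G_0$, we also get $H^*L_0$.

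For other $t$, all groups have finite exponent by Lemma~\ref{lem:bounded}. So $H^0L_t=0$, and $H^1L_t$ is determined by the differentials out of $H^0(L_t/p)$. By (\ref{eq:periodic}) the only one is $d_{\nu(k)+1}v_1^t\doteq v_1^{t-1}h_0$.

For $H^3$, use Lemma~\ref{lem:H3} if $p\mid k$, and Propositions~\ref{prop:dual} and~\ref{prop:X} otherwise. For $H^2$, use Lemma~\ref{lem:H2} if $p\nmid k-2$. Otherwise $H^1M_{t^*}=(H^2L_t)^\vee$ has finite exponent, so it is the torsion subgroup of $H^2P_{t^*}$. This is $R(t)$ by Proposition~\ref{prop:G}.
\end{proof}

\section{$K(2)$-local computations}\label{sec:K2}

For $j\in\ZZ_p$, let $S\bra{j}$ be the invertible $K(2)$-local spectrum with Morava module $E_*\otimes\bra{\det}^j$. By Hopkins' theorem, every element of $\mathrm{Pic}_{K(2)}$ is uniquely of the form $S^{qt-s}\wedge S\bra{-j}$ with $t\in T$, $0\le s<q$, and $j\in\ZZ_p$. The homotopy group of $S_{K(2)}$ in this degree is $\pi_{qt-s}S\bra{j}$.

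\begin{thm}\label{thm:Pic}
For all $t\in T$, $0\le s<q$, and $j\in\ZZ_p$, we have
$$ \pi_{qt-s}S\bra{j}\cong (H^sL_t)[\,p(k+2j)\,]\ \oplus\ (H^{s-1}L_t)/p(k+2j), $$
where $H^*L_t$ is given by Theorem~\ref{thm:main} and $N[a]$ is the kernel of $a$ on $N$. Moreover $\pi_{qt-s}E^{h\GG_2^1}\cong H^sL_t$.
\end{thm}

\begin{proof}
The descent spectral sequences \cite{DH} are concentrated in filtrations $\le4$ and in a single class of internal degrees modulo $q\ge8$. They have no differentials and no extensions. This gives the second assertion, and shows that
$$ \pi_{qt-s}S\bra{j}\cong H^s(\GG_2;L_t\otimes\bra{\det}^j). $$
The central element $1+p$ acts on the coefficients by the scalar $(1+p)^{k+2j}$. By (\ref{eq:split}), this cohomology is that of the fiber of $(1+p)^{k+2j}-1\doteq p(k+2j)$ on the cochains of $\GG_2^1$. A complex of $\ZZ_p$-modules is quasi-isomorphic to its cohomology, and the formula follows.
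\end{proof}

\begin{cor}\label{cor:exp}
The group $\pi_{qt-s}S\bra{j}$ is annihilated by $p^2k(k-2)$. For every finite value of $\nu(k(k-2))$, this exponent is attained. The group has finite exponent except in the following seven cases, where it is free over $\ZZ_p$:
\begin{itemize}
\item $(t,j)=(0,0)$ and $s=0,1,3,4$, each of rank one;
\item $(t,j)=(\tau,-1)$ and $s=1,2,3$, of ranks $1,2,1$.
\end{itemize}
\end{cor}

\begin{proof}
Only sharpness needs comment. Finitely many digits fix $N=\nu(k(k-2))$. Follow them by a $2$, then $N+2$ zeros, then $N+2$ ones, then a $2$. This gap contributes a summand $\ZZ/p^{N+2}$ to $R(t)$. Now take $j=-k/2$ and $s=2$.
\end{proof}

\begin{rmk}
For $j=0$, Theorem~\ref{thm:Pic} depends on $R(t)$ and $R(t^*)$ only modulo $pk$. There the links no longer couple different generators:
$$ R(t)/pk\cong\bigoplus_\gamma\ZZ_p/(p^{c(\gamma)},pk),\qquad R(t^*)/pk\cong\bigoplus_\gamma\ZZ_p/(p^{i'(\gamma)},pk). $$
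The second sum runs over the finite gaps of $t^*$, with $i'(\gamma)=i(\gamma)$ if $\gamma$ is linked to a gap and $i'(\gamma)=i(\gamma)+1$ otherwise. These are the orders in the families $X^\infty$ and $G^\infty\oplus G^\infty_\infty$ of \cite[Sec.~9]{Behrens}. In integer degrees each appears twice in Theorem~\ref{thm:Pic}, once as a kernel and once as a cokernel. This accounts for the matching of torsion bounds observed there.
\end{rmk}

\begin{ex}
Let $t=p^3-p-1$, the degree of $\beta_{p^2-p}$. Its digits are $(1,0,1,p-1,p-1,\dots)$, and $k\equiv1\bmod p$. There is one gap, with $c=2$ and $i=1$, so $R(t)=\ZZ/p^2$. Hence
$$ \pi_{qt-2}S\bra{j}\cong\ZZ/p\ \oplus\ \begin{cases}\ZZ/p^2,&2j\equiv-1\bmod p,\\ \ZZ/p,&\text{otherwise.}\end{cases} $$
In particular $\beta_{p^2-p}$ is nonzero and divisible by $p$ in the half sphere. This divisibility is invisible both in the untwisted sphere and in its Gross-Hopkins dual.
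\end{ex}

\begin{thebibliography}{99}

\bibitem{Coheight} T.~Barthel, L.~Mann, R.~Ray, T.~M.~Schlank, A.~Senger, J.~Weinstein, X.~Zhou, \emph{On the chromatic splitting conjecture in coheight $1$}, arXiv:2611.27879.

\bibitem{BSSW} T.~Barthel, T.~M.~Schlank, N.~Stapleton, J.~Weinstein, \emph{On the rationalization of the $K(n)$-local sphere}, arXiv:2402.00960.

\bibitem{Behrens} M.~Behrens, \emph{The homotopy groups of $S_{E(2)}$ at $p\ge5$ revisited}, Adv. Math. 230 (2012), 458--492; arXiv:1002.0807.

\bibitem{DH} E.~S.~Devinatz, M.~J.~Hopkins, \emph{Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups}, Topology 43 (2004), 1--47.

\bibitem{Dupont} J.~L.~Dupont, \emph{Simplicial de Rham cohomology and characteristic classes of flat bundles}, Topology 15 (1976), 233--245.

\bibitem{GoerssHopkins} P.~G.~Goerss, M.~J.~Hopkins, \emph{Comparing dualities in the $K(n)$-local category}, arXiv:2011.02011.

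\bibitem{GH} M.~J.~Hopkins, B.~H.~Gross, \emph{The rigid analytic period mapping, Lubin-Tate space, and stable homotopy theory}, Bull. Amer. Math. Soc. 30 (1994), 76--86.

\bibitem{HS} M.~Hovey, N.~P.~Strickland, \emph{Morava $K$-theories and localisation}, Mem. Amer. Math. Soc. 139 (1999), no.~666.

\bibitem{Lader} O.~Lader, \emph{Une r\'esolution projective pour le second groupe de Morava pour $p\ge5$ et applications}, thesis, Universit\'e de Strasbourg, 2013.

\bibitem{MRW} H.~R.~Miller, D.~C.~Ravenel, W.~S.~Wilson, \emph{Periodic phenomena in the Adams-Novikov spectral sequence}, Ann. of Math. 106 (1977), 469--516.

\bibitem{FG} OpenAI, \emph{Finite generation for the $K(n)$-local sphere}, preprint, 2026, github.com/openai/math.

\bibitem{PV} E.~C.~Peterson, P.~VanKoughnett, \emph{$H^*M_1^1$ via Devinatz-Hopkins}, arXiv:2612.13530.

\bibitem{Shimomura} K.~Shimomura, \emph{On the Adams-Novikov spectral sequence and products of $\beta$-elements}, Hiroshima Math. J. 16 (1986), 209--224.

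\bibitem{SY} K.~Shimomura, A.~Yabe, \emph{The homotopy groups $\pi_*(L_2S^0)$}, Topology 34 (1995), 261--289.

\bibitem{Strickland} N.~P.~Strickland, \emph{Gross-Hopkins duality}, Topology 39 (2000), 1021--1033.

\bibitem{SW} P.~Symonds, T.~Weigel, \emph{Cohomology of $p$-adic analytic groups}, in: New Horizons in Pro-$p$ Groups, Birkh\"auser, Boston, 2000, 349--410.

\end{thebibliography}

\end{document}
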